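\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title[The sharp gap bound for convex integrals]{The sharp gap bound for the $W^{1,q}$ regularity of minimizers of convex integrals with non-standard growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exponents $1<p\le q$ for which all local minimizers of autonomous, strongly $p$-convex integrals with $q$-growth belong to $W^{1,q}_{\loc}$. For vector-valued maps of $n$ variables they are exactly those with $(n-1)(q-p)\le\min\{p+q,pq\}$. In the plane this is no restriction, and for $n\ge3$, $p\ge 2$ it reads $q\le np/(n-2)$. In the whole range we also prove that $V_p(Du)\in W^{1,2}_{\loc}$. The integrand is only of class $\mathcal C^1$, with no special structure and no upper bound on its second derivatives, and the minimizer may be constrained by a semiconvex obstacle.
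\end{abstract}

\maketitle

\section{Introduction}

When an integrand is bounded from below by $|\xi|^p$ and from above by $1+|\xi|^q$, with $p<q$, the direct method produces minimizers in $W^{1,p}$, while the usual tools of regularity theory work in $W^{1,q}$. Passing from the first space to the second has been the basic step of the subject since its foundation by Marcellini \cite{M89,M91}. The examples in \cite{Gia,M91} show that this step requires a bound on the gap between $p$ and $q$. For integrands with H\"older dependence on $x$, the correct bound was identified by Esposito, Leonetti and Mingione \cite{ELM04}. For autonomous integrands it has remained unknown.

Let us recall the known sufficient conditions for vector-valued maps of $n$ variables. Under natural growth conditions, which bound the integrand but not its Hessian from above, Carozza, Kristensen and Passarelli di Napoli \cite{CKP14} proved $W^{1,q}_{\loc}$ regularity for
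\[
q<\frac{np}{n-1}.
\]
Eleuteri and Passarelli di Napoli \cite{EP} carried their duality method over to scalar obstacle problems, with the same bound. Within that range Koch \cite{K} obtained global results for vectorial obstacle problems. If $p\ge2$ and the Hessian has growth $q-2$, the theorem of \cite{ELM99} was improved by Sch\"affner \cite{S21} to
\[
\frac qp<1+\min\Big\{1,\frac2{n-1}\Big\},
\]
and the question of optimality is left open in \cite{S21}. Larger gaps, including $q<np/(n-2)$, were reached by De Filippis, Koch and Kristensen \cite{DKK} for the subclass of integrands with Legendre growth, whose Hessian is bounded by a suitable power of their gradient. Without such structure, the results above require $q<2p$ in the plane. The planar Lipschitz estimate of \cite{S24} for scalar minimizers requires $q<3p$.

In this paper we find the exact condition, endpoints included. We treat free minimizers and solutions to obstacle problems at the same time.

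Let $\Omega\subset\R^n$ be open, $n\ge2$, $N\ge1$ and $1<p\le q<\infty$. We consider integrands $F:\R^{N\times n}\to\R$ of class $\mathcal C^1$ such that
\begin{gather}
\ell|\xi|^p\le F(\xi)\le L(1+|\xi|^q),\tag{H1}\\
\nu|V_p(\xi)-V_p(\zeta)|^2\le F(\xi)-F(\zeta)-\langle F'(\zeta),\xi-\zeta\rangle\tag{H2}
\end{gather}
for all $\xi,\zeta$. Here $\ell,L,\nu>0$ and $V_p(\xi)=(1+|\xi|^2)^{\frac{p-2}4}\xi$.

The constraint is described by a set of indices $I\subset\{1,\dots,N\}$ and an obstacle $\psi:\Omega\to\R^N$. We assume that $\psi$ is \emph{locally semiconvex}: every point has a neighbourhood on which the functions $\psi^\alpha+C|x|^2$ are convex for some $C$. This holds, for instance, if $\psi\in W^{2,\infty}_{\loc}$. We write $v\succeq\psi$ if $v^\alpha\ge\psi^\alpha$ a.e.\ for every $\alpha\in I$. A map $u\in W^{1,p}_{\loc}(\Omega;\R^N)$ is a \emph{local minimizer} if $u\succeq\psi$, $F(Du)\in L^1_{\loc}(\Omega)$ and
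\begin{equation}\label{min}
\int_U F(Du)\,dx\le\int_U F(Dv)\,dx
\end{equation}
for all open $U\Subset\Omega$ and all $v\in u+W^{1,p}_0(U;\R^N)$ with $v\succeq\psi$. The unconstrained problem corresponds to $I=\emptyset$, $\psi=0$.

\begin{theorem}\label{main}
Let $F$ be a $\mathcal C^1$ function satisfying {\rm(H1)} and {\rm(H2)}, let $\psi$ be locally semiconvex, and assume that
\begin{equation}\label{gap}
(n-1)(q-p)\le\min\{p+q,\ pq\}.
\end{equation}
Then every local minimizer $u$ satisfies
\[
V_p(Du)\in W^{1,2}_{\loc}(\Omega;\R^{N\times n})\qquad\text{and}\qquad u\in W^{1,q}_{\loc}(\Omega;\R^N).
\]
In particular $F'(Du)\in L^{q'}_{\loc}$, and the variational inequality
\begin{equation}\label{VI}
\int_\Omega\langle F'(Du),D\varphi\rangle\,dx\ge0
\end{equation}
holds for all compactly supported $\varphi\in W^{1,q}(\Omega;\R^N)$ with $u+\varphi\succeq\psi$.
\end{theorem}

For $n=2$, condition \eqref{gap} always holds. Thus planar minimizers have gradients in every $L^t_{\loc}$, $t<\infty$, however large the gap is. For $n\ge3$ the condition reads
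\[
q\le\frac{np}{n-2}\quad\text{if }\ p\ge2-\frac2n,\qquad\qquad
q\le\frac{(n-1)p}{n-1-p}\quad\text{if }\ p\le2-\frac2n .
\]
Neither bound can be relaxed.

\begin{theorem}\label{sharp}
Let $n\ge3$ and $p>1$.
\begin{itemize}
\item[(i)] For every $0<s<(n-2)/p$ there exist $N$, an integrand $F\in\mathcal C^\infty(\R^{N\times n})$ satisfying {\rm(H1)} with $q=p$ and
\begin{equation}\label{controlled}
c(1+|\xi|^2)^{\frac{p-2}2}\,\mathrm{Id}\le F''(\xi)\le C(1+|\xi|^2)^{\frac{p-2}2}\,\mathrm{Id},
\end{equation}
and an unconstrained local minimizer $u$ in the unit ball with $c|x|^{-s}\le|Du(x)|\le C|x|^{-s}$.
\item[(ii)] If $q\ge p$ violates \eqref{gap}, there exist $N$, $\Omega$, a $\mathcal C^1$ integrand satisfying {\rm(H1)} and {\rm(H2)}, and an unconstrained local minimizer which is not in $W^{1,q}_{\loc}(\Omega;\R^N)$.
\end{itemize}
\end{theorem}

Part (i) follows the line of the homogeneous examples of \v Sver\'ak and Yan \cite{SY}, and reaches every exponent below $(n-2)/p$. It accounts for the first bound. The necessity of the second bound comes from Marcellini's example \cite[Theorem 6.1]{M91}. That bound is also the sharp one for the local boundedness of scalar minimizers \cite{HS}.

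\begin{remark}
In view of \eqref{controlled}, for $p\ge2-2/n$ condition \eqref{gap} remains necessary among smooth integrands whose Hessian has growth $q-2$. So it is also the exact condition in the nondegenerate class considered in \cite{S21}. The number $N$ in Theorem \ref{sharp} depends on the exponents, and we do not claim that $q\le np/(n-2)$ is necessary for a fixed $N$, such as $N=1$. We also note that our assumption on the obstacle is not comparable with the assumption $\psi\in W^{2,q}_{\loc}$ of \cite{EP}.
\end{remark}

We close with a description of the method. Let $\sigma=F'(Du)$ be the stress and let $\tau_h$ be the finite difference operator. The difference quotient technique bounds the integral of $\langle\tau_h\sigma,\tau_hDu\rangle$ by a power of $|h|$. From this one normally retains only the fractional differentiability of $V_p(Du)$, since under our assumptions the integrand does not control $\tau_h\sigma$. The main new point is that such a bound still improves the \emph{integrability} of $\sigma$. When it gives $|Du|^{p+\kappa}\in L^1$ through the Sobolev inequality, it also gives $|\sigma|^{(q+\kappa)/(q-1)}\in L^1$, with the same $\kappa$ (Lemma \ref{sobolev}).

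We apply this fact on hyperplanes. This is made possible by cut-off functions adapted to the solution, an idea of Bella and Sch\"affner \cite{BS} also used in \cite{S21,K}. We then iterate, as in \cite{CKP14}. The gain at each stage is governed by the polynomial
\[
\big[pq-(n-1)(q-p)\big]+\big[p+q-(n-1)(q-p)\big]\kappa+\kappa^2,
\]
and \eqref{gap} says precisely that its coefficients are nonnegative. To get past the rate $|h|$ we put both differences on $u$, in the spirit of \cite{CKP11}. Since the adapted cut-off functions are merely Lipschitz, this requires a Caccioppoli inequality which contains only their first derivatives and evaluates $\sigma$ only on the selected hyperplanes.

\section{Notations and Preliminary Results}

Throughout the paper
\[
k=n-1,\qquad Q_r=(-r,r)^n,\qquad\tau_hf=f(\cdot+h)-f,\qquad\Delta_hf=\tau_hf+\tau_{-h}f .
\]
The H\"older conjugate of an exponent $a$ is $a'$. The letters $c,C$ stand for positive constants whose value may change. We omit target spaces from the notation. The following estimates are standard, see \cite[Lemma 8.3]{Giu} and its proof.

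\begin{lemma}\label{V}
Let $p>1$ and $E(\xi)=(1+|\xi|^2)^{p/2}$. The three quantities
\[
|V_p(\xi)-V_p(\zeta)|^2,\qquad(1+|\xi|^2+|\zeta|^2)^{\frac{p-2}2}|\xi-\zeta|^2,\qquad E(\xi)-E(\zeta)-\langle E'(\zeta),\xi-\zeta\rangle
\]
are comparable, with constants independent of $\xi$ and $\zeta$.
\end{lemma}

\subsection{Consequences of convex duality}
Let $G\in\mathcal C^1(\R^{N\times n})$ satisfy
\begin{equation}\label{G}
-L\le G(\xi)\le L(1+|\xi|^q)\qquad\text{and}\qquad\text{(H2)}.
\end{equation}
We set
\[
Z(\xi)=(1+|\xi|^2)^{1/2},\qquad S(\xi)=|G'(\xi)|^{\frac1{q-1}},\qquad\M(\xi,\zeta)=\langle G'(\xi)-G'(\zeta),\xi-\zeta\rangle .
\]
By (H2),
\begin{equation}\label{mono}
\M(\xi,\zeta)\ge2\nu|V_p(\xi)-V_p(\zeta)|^2 .
\end{equation}

\begin{lemma}\label{pointwise}
There are constants $c,C$ and $M\ge1$, depending only on $n,N,p,q,\nu,L$, with the following properties.
\begin{itemize}
\item[(i)] $S(\xi)\le CZ(\xi)$ and $\langle G'(\xi),\xi\rangle\ge cS(\xi)^q-C$.
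\item[(ii)] If $Z(\xi)\ge MZ(\zeta)$, then $Z(\xi)^p\le C\M(\xi,\zeta)$. If $S(\xi)\ge MZ(\zeta)$, then $S(\xi)^q\le C\M(\xi,\zeta)$.
\item[(iii)] $|\xi-\zeta|\le C\M(\xi,\zeta)^\theta\,(Z(\xi)+Z(\zeta))^{1-p\theta}$ for $0\le\theta\le\frac12$.
\item[(iv)] $|\langle G'(\xi_1)-G'(\xi_3),\xi_1-\xi_2\rangle|\le\M(\xi_1,\xi_2)+\M(\xi_1,\xi_3)+\M(\xi_2,\xi_3)$.
\end{itemize}
\end{lemma}

\begin{proof}
The first part of (i) is the usual gradient bound for convex functions of $q$-growth. The Fenchel conjugate $G^*$ satisfies $G^*(\zeta)\ge c|\zeta|^{q'}-L$. Therefore
\[
\langle G'(\xi),\xi\rangle-G(\xi)=G^*(G'(\xi))\ge cS(\xi)^q-L,
\]
which completes (i).

Put $B(\zeta,\xi)=G(\zeta)-G(\xi)-\langle G'(\xi),\zeta-\xi\rangle\ge0$, so that $\M(\xi,\zeta)=B(\zeta,\xi)+B(\xi,\zeta)$. By Young's inequality,
\[
\M(\xi,\zeta)\ge B(\zeta,\xi)=G(\zeta)+G^*(G'(\xi))-\langle G'(\xi),\zeta\rangle\ge cS(\xi)^q-CZ(\zeta)^q .
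\]
This gives the second part of (ii).

Let $W=Z(\xi)+Z(\zeta)$ and $t=|\xi-\zeta|/W\le1$. By \eqref{mono} and Lemma \ref{V}, $t^2W^p\le C\M(\xi,\zeta)$. If $Z(\xi)\ge2Z(\zeta)$, then $t\ge1/3$, which proves the first part of (ii). The inequality $t\le t^{2\theta}$ proves (iii). Finally, (iv) follows from the identity
\[
\langle G'(\xi_1)-G'(\xi_3),\xi_1-\xi_2\rangle=B(\xi_2,\xi_1)+B(\xi_1,\xi_3)-B(\xi_2,\xi_3).\qedhere
\]
\end{proof}

\subsection{An approximation result}
As in \cite{CKP14,EP}, we approximate the integrand from below.

\begin{lemma}\label{approx}
Let $F\in\mathcal C^1$ satisfy {\rm(H1)} and {\rm(H2)}. There are $\mathcal C^1$ functions $F_j\nearrow F$ which satisfy \eqref{G} and $F_j(\xi)\ge c|\xi|^p-C$ with constants independent of $j$, and for which $|F_j'(\xi)|\le C_j(1+|\xi|)^{p-1}$.
\end{lemma}

\begin{proof}
By Lemma \ref{V} and (H1), the function $H=F-c_0E$ is convex and bounded below if $c_0>0$ is small. The functions
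\[
H_j(\xi)=\min_\zeta\{H(\zeta)+j|\xi-\zeta|\}
\]
are convex and $j$-Lipschitz, and $\inf H\le H_j\nearrow H$. If the minimum is attained at $\zeta$, then $H(\zeta+\cdot)+j|\xi-\zeta|$ touches $H_j(\xi+\cdot)$ from above at the origin. Hence the convex function $H_j$ is differentiable everywhere, and so it is $\mathcal C^1$. Take $F_j=c_0E+H_j$.
\end{proof}

\subsection{Slices and cut-off functions}
The \emph{slices} of $Q_R$ are the $k$-dimensional cubes $\Pi^i_t=\{x\in Q_R:x_i=t\}$, where $1\le i\le n$ and $|t|<R$. We denote their family by $\PP_R$. For a nonnegative function $\Phi$ of the slice we write
\[
\int_{\PP_R}\Phi=\sum_{i=1}^n\int_{-R}^R\Phi(\Pi^i_t)\,dt .
\]
The next lemma is a variant of \cite[Lemma 3]{BS}.

\begin{lemma}\label{cutoff}
Let $1\le r<R$, $d=(R-r)/3$, $|h|\le d$ and $\int_{\PP_R}\Phi<\infty$. Call a slice $\Pi^i_t$ \emph{good} if $|t|<r+d$ and
\[
\Phi(\Pi^i_t)+\Phi(\Pi^i_{t+h_i})\le\frac4d\int_{\PP_R}\Phi .
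\]
There is a Lipschitz function $\eta$ with $\one_{Q_r}\le\eta\le\one_{Q_{r+d}}$ such that, for each $i$, $|D_i\eta|\le2/d$ and $D_i\eta=0$ a.e.\ outside the union of the good slices $\Pi^i_t$.
\end{lemma}

\begin{proof}
Fix $i$. By Chebyshev's inequality, the good values of $t$ fill at least half of each of the intervals $(r,r+d)$ and $(-r-d,-r)$. So there is a Lipschitz function $\eta_i$ with $\one_{(-r,r)}\le\eta_i\le\one_{(-r-d,r+d)}$ whose derivative is bounded by $2/d$ and vanishes a.e.\ outside the good values. Take $\eta(x)=\prod_i\eta_i(x_i)$.
\end{proof}

We shall also need norms on a slice which distinguish the scales below and above a given $\delta>0$. Extend $f:\Pi\to\R$ by zero to the hyperplane containing $\Pi$, identified with $\R^k$. For $1\le a\le b<\infty$ set
\[
[f]_{a,b}=\Big(\delta^{-k}\int_{\R^k}\|f\|_{L^a(U_y)}^b\,dy\Big)^{1/b},\qquad U_y=y+(0,\delta)^k .
\]
The same notation is used for matrix-valued $f$. This norm is translation invariant, and
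\begin{equation}\label{amalgam}
[f]_{a,b}\le\delta^{k(\frac1a-\frac1t)}\|f\|_{L^t(\Pi)}\qquad\text{for }a\le t\le b .
\end{equation}
To see this, apply H\"older's inequality on $U_y$, use $\|f\|^b_{L^t(U_y)}\le\|f\|_{L^t(\Pi)}^{b-t}\|f\|^t_{L^t(U_y)}$, and integrate in $y$.

\subsection{A Sobolev inequality for the stress}
For $\kappa>0$ we put
\begin{equation}\label{beta}
\beta(\kappa)=\frac{k\kappa}{p+\kappa}.
\end{equation}
This is an increasing bijection from $(0,\infty)$ onto $(0,k)$. Let $G$ satisfy \eqref{G}, let $\Pi\subset\R^k$ be a cube of side at least $2$, and let $z:\Pi\to\R^{N\times n}$ be measurable. We abbreviate $Z(x)=Z(z(x))$, $S(x)=S(z(x))$ and $\M(x,y)=\M(z(x),z(y))$. For $0\le\delta\le1$ and $\beta=\beta(\kappa)$ define
\begin{equation}\label{K}
K_\delta=\int_\Pi(Z^p+S^q)\,dx+\iint_{\{x,y\in\Pi,\ |x-y|\le1\}}\frac{\M(x,y)}{(|x-y|+\delta)^{k+\beta}}\,dx\,dy .
\end{equation}
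Note that $K_\delta\ge1$. The proof of the next lemma borrows the measure-theoretic approach of Savin and Valdinoci to the fractional Sobolev inequality, see \cite[Section 6]{DPV}.

\begin{lemma}\label{sobolev}
Let $0<\delta\le1$, $a=\delta^\beta K_\delta<\infty$ and $\lambda=(a\delta^{-k})^{1/p}$. Then
\begin{equation}\label{sob1}
\int_\Pi\big(Z^p\min\{Z,\lambda\}^\kappa+S^q\min\{S,\lambda\}^\kappa\big)\,dx\le CK_\delta^{1+\kappa/p}=Ca\lambda^\kappa .
\end{equation}
Moreover
\begin{equation}\label{sob2}
\int_\Pi\big(Z^{p+\kappa}+S^{q+\kappa}\big)\,dx\le CK_0^{1+\kappa/p}.
\end{equation}
The constant $C$ depends only on $n,N,p,q,\nu,L,\kappa$.
\end{lemma}

\begin{proof}
Since $k-\beta=kp/(p+\kappa)$, we have $K_\delta^{1+\kappa/p}=\delta^k\lambda^{p+\kappa}=a\lambda^\kappa$. Set
\[
J=K_\delta^{1+\kappa/p}+\int_\Pi\min\{Z,\lambda\}^{p+\kappa}\,dx<\infty .
\]
Fix $x\in\Pi$ with $S(x)>0$, and let
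\[
\mu=\min\{S(x),\lambda\},\qquad\rho=C_0(J\mu^{-p-\kappa})^{1/k},
\]
with a large constant $C_0\ge1$. Then $\rho\ge\delta$, and by Chebyshev's inequality
\[
|\{Z>\mu/M\}|\le M^{p+\kappa}J\mu^{-p-\kappa}=M^{p+\kappa}C_0^{-k}\rho^k .
\]
Suppose that $\rho\le1$. If $C_0$ is large enough, the points $y\in\Pi$ with $|x-y|<\rho$ and $Z(y)\le\mu/M$ form a set of measure at least $c\rho^k$. At these points $S(x)^q\le C\M(x,y)$ by Lemma \ref{pointwise}(ii). Hence
\[
S(x)^q\rho^{-\beta}\le S(x)^q+C\int_{\{y\in\Pi,\ |x-y|\le1\}}\frac{\M(x,y)}{(|x-y|+\delta)^{k+\beta}}\,dy .
\]
This inequality is trivial if $\rho>1$. Its left-hand side equals $C_0^{-\beta}J^{-\beta/k}S(x)^q\mu^\kappa$.

The same argument applies with $Z(x)^p$ in place of $S(x)^q$ and $\mu=\min\{Z(x),\lambda\}$. Integrating in $x$, we find that the left-hand side of \eqref{sob1} is at most $CJ^{\beta/k}K_\delta$. We also have $K_\delta^{1+\kappa/p}\le J^{\beta/k}K_\delta$. Thus $J\le CJ^{\beta/k}K_\delta$, that is, $J\le CK_\delta^{1+\kappa/p}$, and \eqref{sob1} follows.

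If $K_0<\infty$, let $\delta\downarrow0$. Then $K_\delta\nearrow K_0$ and $\lambda\nearrow\infty$, so \eqref{sob2} follows by monotone convergence.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
The proof has seven steps. Steps 1 and 2 introduce the approximating problems and their basic bounds. Steps 3 and 4 contain two Caccioppoli inequalities. Step 5 provides a first decay rate for the finite differences, and Steps 6 and 7 raise it to the quadratic rate.

The problem is invariant under $u\mapsto u(x_0+\rho\,\cdot)/\rho$, with the same change in $\psi$. We may therefore assume that $Q_7\Subset\Omega$ and prove that $V_p(Du)\in W^{1,2}(Q_1)$. On $Q_7$ the obstacle is Lipschitz and satisfies $\Delta_h\psi^\alpha\ge-C|h|^2$. By \eqref{gap},
\begin{equation}\label{beta0}
\beta_0:=1-k\Big(\frac1p-\frac1q\Big)\ge0,
\end{equation}
so $W^{1,p}$ embeds into $L^q$ on $k$-dimensional cubes.

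\medskip
{\it Step 1. The approximating problems.}\quad
Let $F_j$ be given by Lemma \ref{approx}. Let $u_j$ minimize $\int_{Q_7}F_j(Dv)\,dx$ among all $v\in u+W^{1,p}_0(Q_7)$ with $v\succeq\psi$, and let $m_j$ be the minimum value. Since $F_j$ has $p$-growth, $F_j'(Du_j)\in L^{p'}(Q_7)$ and
\begin{equation}\label{VIj}
\int\langle F_j'(Du_j),D\varphi\rangle\,dx\ge0\qquad\text{if }\varphi\in W^{1,p}_0(Q_7),\quad u_j+\varphi\succeq\psi .
\end{equation}
The numbers $m_j$ are nondecreasing and do not exceed $\int_{Q_7}F(Du)\,dx$. So $(u_j)$ is bounded in $W^{1,p}(Q_7)$. Any weak limit point $\bar u$ is admissible in \eqref{min}, and by lower semicontinuity $\int_{Q_7}F_i(D\bar u)\,dx\le\lim_jm_j$ for every $i$. Letting $i\to\infty$ and using the minimality of $u$, we obtain $m_j\to\int_{Q_7}F(Du)\,dx$. Now (H2) for $F_j$ and \eqref{VIj} give
\begin{equation}\label{conv}
c\int_{Q_7}|V_p(Du)-V_p(Du_j)|^2\,dx\le\int_{Q_7}F_j(Du)\,dx-m_j\longrightarrow0 .
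\end{equation}
In particular the functions $|Du_j|^p$ are equi-integrable on $Q_7$.

From now on we drop the index and write
\[
v=u_j,\qquad w=v-\psi,\qquad\sigma=F_j'(Dv).
\]
We define $Z(x)$, $S(x)$ and $\M(x,y)$ as in Section 2, with $G=F_j$ and $z=Dv$. Thus $|\sigma|=S^{q-1}$ and $\M(x,x+h)=\langle\tau_h\sigma,\tau_hDv\rangle(x)$. Constants may depend on $F$, $u$ and $\psi$, but never on $j$, $h$ or $\delta$. The quantity to be estimated is
\[
\omega(r,\delta)=\sup_{|h|\le\delta}\int_{Q_r}\M(x,x+h)\,dx,\qquad1\le r\le5,\quad0<\delta\le1 .
\]

\medskip
{\it Step 2. A uniform bound for the stress.}\quad
Apply Lemma \ref{cutoff} with $r=6$, $R=7$, $h=0$ and $\Phi(\Pi)=\|w\|^p_{W^{1,p}(\Pi)}$. The Sobolev inequality on the good slices gives $\int|D\eta|^q|w|^q\,dx\le C$. Taking $\varphi=-\eta^qw$ in \eqref{VIj} and using Lemma \ref{pointwise}(i), we get
\[
c\int\eta^q|\sigma|^{q'}dx-C\le\int\eta^q\langle\sigma,Dv\rangle\,dx\le\int\eta^{q-1}|\sigma|\big(|D\psi|+q|D\eta||w|\big)\,dx .
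\]
The first integral is finite because $q'\le p'$. Young's inequality yields
\begin{equation}\label{stress}
\int_{Q_6}(Z^p+S^q)\,dx\le C .
\end{equation}

After this point the obstacle enters only through the following fact. If $\varepsilon\ge0$ and $\varphi\in W^{1,p}_0(Q_5)$, then
\begin{equation}\label{test}
\varphi^\alpha\ge-2w^\alpha-\varepsilon\ \text{ for all }\alpha\in I\qquad\Longrightarrow\qquad-\int\langle\sigma,D\varphi\rangle\,dx\le C\varepsilon .
\end{equation}
Indeed, fix $0\le\chi\in\mathcal C_0^\infty(Q_6)$ with $\chi=1$ on $Q_5$. Then $\frac12(\varphi+\varepsilon\chi\,(1,\dots,1))$ is admissible in \eqref{VIj}, and $\int|\sigma||D\chi|\,dx\le C$ by \eqref{stress}.

\medskip
{\it Step 3. A Caccioppoli inequality with first differences.}\quad
Let $1\le r<R\le5$, $d=(R-r)/3$, $0<\delta\le\min\{1,d\}$ and $p\le m\le q$. We claim that
\begin{equation}\label{cacc1}
\omega(r,\delta)\le C\delta+Cd^{-1-\frac qp}\,\delta^{\beta_0}\Big(\int_{\PP_R}[\sigma]_{q',m'}^{p/q}\Big)^{q/p}\int_{\PP_R}[Z]_{p,m},
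\end{equation}
where the norms are taken at scale $\delta$ and $C$ is independent of $r$ and $R$.

Fix $|h|\le\delta$ and let $\eta$ be given by Lemma \ref{cutoff} for $\Phi=[\sigma]_{q',m'}^{p/q}$. The map
\[
\varphi=-\tau_{-h}(\eta\,\tau_hv)=\eta\,\tau_hv+\eta(\cdot-h)\,\tau_{-h}v
\]
satisfies the hypothesis of \eqref{test} with $\varepsilon=C\delta$, because $\tau_{\pm h}v^\alpha\ge-w^\alpha-C\delta$ for $\alpha\in I$. Hence $\int\langle\tau_h\sigma,D(\eta\tau_hv)\rangle\,dx\le C\delta$, and so
\begin{equation}\label{c1}
\int\eta\,\M(x,x+h)\,dx\le C\delta+\sum_{i=1}^n\int|D_i\eta||\tau_h\sigma||\tau_hv|\,dx .
\end{equation}

Fix $i$ and consider a slice $\Pi^i_t$ with $|t|<r+d$. If a cube $U_y$ in its hyperplane meets $Q_{r+d}$, then $U_y+sh\subset Q_R$ for $0\le s\le1$. For a.e.\ $t$, the Sobolev inequality on such cubes gives
\begin{align*}
\|\tau_hv\|_{L^q(U_y)}&\le C\delta^{\beta_0}\big\|\,|\tau_hDv|+\delta^{-1}|\tau_hv|\,\big\|_{L^p(U_y)}\\
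&\le C\delta^{\beta_0}\Big\|Z+Z(\cdot+h)+\int_0^1Z(\cdot+sh)\,ds\Big\|_{L^p(U_y)} .
\end{align*}
Multiply by $\delta^{-k}\|\tau_h\sigma\|_{L^{q'}(U_y)}$ and integrate over these $y$. Denote by $f_1(t)$ and $f_2(t)$ the values of $[\sigma]_{q',m'}$ and $[Z]_{p,m}$ on $\Pi^i_t$. The inequalities of H\"older and Minkowski give
\[
\int_{\Pi^i_t\cap Q_{r+d}}|\tau_h\sigma||\tau_hv|\le C\delta^{\beta_0}\big(f_1(t)+f_1(t+h_i)\big)\Big(f_2(t)+f_2(t+h_i)+\int_0^1f_2(t+sh_i)\,ds\Big).
\]
On good slices $f_1(t)+f_1(t+h_i)\le C(d^{-1}\int_{\PP_R}\Phi)^{q/p}$. Integrating over the good $t$ and inserting the result in \eqref{c1}, we obtain \eqref{cacc1}.

As a first application take $r=2$, $R=5$ and $m=q$. By \eqref{amalgam}, $[\sigma]_{q',q'}\le\|\sigma\|_{L^{q'}(\Pi)}$ and, for every $\lambda\ge0$,
\[
[Z]_{p,q}\le\|Z\one_{\{Z>\lambda\}}\|_{L^p(\Pi)}+C\lambda\delta^{1-\beta_0}.
\]
Therefore $\omega(2,\delta)\le C(1+\lambda)\delta+C\delta^{\beta_0}\|Z\one_{\{Z>\lambda\}}\|_{L^p(Q_5)}$. By the equi-integrability noted in Step 1,
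\begin{equation}\label{initial}
\omega(2,\delta)\le C\delta^{\beta_0}\quad\text{for }0<\delta\le1,\qquad\qquad\lim_{\delta\to0}\ \sup_j\ \omega(2,\delta)=0 .
\end{equation}

\medskip
{\it Step 4. A Caccioppoli inequality with second differences.}\quad
Let $1\le r<R\le2$ and $0<\delta\le d=(R-r)/3$. Let $\eta$ be Lipschitz with $0\le\eta\le\one_{Q_{r+d}}$, and set
\[
X=\sup_{|h|\le\delta}\int\eta^2\M(x,x+h)\,dx<\infty .
\]
We claim that
\begin{equation}\label{cacc2}
X\le C\delta^2+C\delta\|D\eta\|_\infty\,\omega(R,\delta)+C\delta\sup_{|h|\le\delta}\int\eta|D\eta||\sigma||\tau_hDv|\,dx .
\end{equation}

Write $\phi=\eta^2$ and fix $|h|\le\delta$. Discrete integration by parts gives
\begin{align*}
\int\phi\,\M(x,x+h)\,dx&=-\int\phi\,\langle\sigma,D\Delta_hv\rangle\,dx+\int\tau_{-h}\phi(x)\,\langle\sigma(x),Dv(x)-Dv(x-h)\rangle\,dx\\
&=:T_1+T_2 .
\end{align*}
By the semiconvexity of $\psi$, \eqref{test} applies to $\varphi=\phi\,\Delta_hv$ with $\varepsilon=C\delta^2$. Moreover
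\[
\Delta_hv(x)=\int_0^1\big(Dv(x+sh)-Dv(x-sh)\big)h\,ds .
\]
Hence
\[
T_1\le C\delta^2+\int|D\phi||\sigma||\Delta_hv|\,dx\le C\delta^2+\delta\int_{-1}^1\int|D\phi||\sigma||\tau_{sh}Dv|\,dx\,ds .
\]
In $T_2$ we use $|\tau_{-h}\phi(x)|\le\delta\int_0^1|D\phi(x-sh)|\,ds$ and substitute $y=x-sh$. With $y_+=y+sh$ and $y_-=y+(s-1)h$, this gives
\[
T_2\le\delta\int_0^1\int|D\phi(y)|\,\big|\langle\sigma(y_+),Dv(y_+)-Dv(y_-)\rangle\big|\,dy\,ds .
\]
Lemma \ref{pointwise}(iv) allows us to move the stress back to the point $y$:
\begin{align*}
\big|\langle\sigma(y_+),Dv(y_+)-Dv(y_-)\rangle\big|&\le|\sigma(y)|\big(|\tau_{sh}Dv(y)|+|\tau_{(s-1)h}Dv(y)|\big)\\
&\quad+\M(y_-,y_+)+\M(y,y_+)+\M(y,y_-).
\end{align*}
Each of the last three terms has integral at most $\omega(R,\delta)$ over $y\in Q_{r+d}$. This proves \eqref{cacc2}.

\medskip
{\it Step 5. An initial rate of decay.}\quad
For $0<b\le2$ consider the property
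\begin{equation}\tag{$\mathrm D_b$}
\sup_j\ \sup_{0<\delta\le1}\ \delta^{-b}\omega(r,\delta)<\infty\qquad\text{for every }r\in[1,3/2).
\end{equation}
Since $\omega(2,\delta)\le C$, only small values of $\delta$ matter here. We show that $(\mathrm D_b)$ holds for some $b>0$. In this step and the next we regard the quantity $K_\delta$ of \eqref{K} as a function of the slice. By Fubini's theorem and \eqref{stress},
\begin{equation}\label{fubini}
\int_{\PP_R}K_\delta\le C+C\int_0^1\frac{\omega(R,\rho)\,\rho^{k-1}}{(\rho+\delta)^{k+\beta(\kappa)}}\,d\rho,\qquad1\le R\le2,\quad0\le\delta\le1 .
\end{equation}
We also use the exponents
\begin{equation}\label{A}
A=\frac{q+\kappa}{q-1},\qquad\vartheta=\frac{1+\kappa/p}{A},\qquad\text{which satisfy}\quad\frac1{q'}\le\vartheta\le\frac qp .
\end{equation}

If $\beta_0>0$, then $(\mathrm D_{\beta_0})$ holds by \eqref{initial}. The rest of this step concerns only the endpoint $\beta_0=0$. In that case \eqref{gap} gives $pq=k(q-p)\le p+q$. Setting $\gamma=q/p>1$, we can rewrite $pq\le p+q$ as
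\begin{equation}\label{gamma}
\frac\gamma{p'}\le\frac1{q'} .
\end{equation}
Fix $m\in(p,q)$, and then $\kappa>0$ so small that $p+\kappa\le m$, $A\le m'$ and $\beta=\beta(\kappa)\le1$. For $1\le r\le2$ define
\[
\Theta(r,\delta)=\delta^{\beta/2}\sup_{\delta\le\rho\le1}\big(1+\rho^{-\beta/2}\omega(r,\rho)\big)\ \ge\ \omega(r,\delta).
\]
By \eqref{initial}, $\Theta\le C$, and $\Theta(2,\delta)\to0$ as $\delta\to0$ uniformly in $j$. Put $a_\delta=\delta^\beta K_\delta$. Since $\omega(R,\rho)\le\max\{1,\rho/\delta\}^{\beta/2}\Theta(R,\delta)$, \eqref{fubini} implies
\begin{equation}\label{adelta}
\int_{\PP_R}a_\delta\le C\,\Theta(R,\delta).
\end{equation}

We now estimate the two norms in \eqref{cacc1}, both taken at scale $\delta$. By \eqref{sob1} with $\lambda=(a_\delta\delta^{-k})^{1/p}$,
\[
\int_{\Pi\cap\{Z>\lambda\}}Z^p\le Ca_\delta,\qquad\int_{\Pi\cap\{Z\le\lambda\}}Z^{p+\kappa}\le Ca_\delta^{1+\kappa/p}\delta^{-k\kappa/p}.
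\]
Apply \eqref{amalgam} to the two parts of $Z$, with $t=p$ and $t=p+\kappa$ respectively. The powers of $\delta$ cancel, and
\[
[Z]_{p,m}\le Ca_\delta^{1/p}.
\]
For the stress we use \eqref{sob1} at the larger scale $\rho=\delta^{1/\gamma}$, where $\lambda=a_\rho^{1/p}\delta^{-k/q}$. It gives
\[
\int_{\Pi\cap\{S>\lambda\}}|\sigma|^{q'}\le Ca_\rho,\qquad\int_{\Pi\cap\{S\le\lambda\}}|\sigma|^A\le Ca_\rho^{1+\kappa/p}\delta^{-k\kappa/q}.
\]
Since $\frac1{q'}-\frac1A=\frac\kappa{qA}$, the powers of $\delta$ cancel again in \eqref{amalgam}, and
\[
[\sigma]_{q',m'}\le C\big(a_\rho^{1/q'}+a_\rho^\vartheta\big).
\]
We insert these bounds in \eqref{cacc1} and use Jensen's inequality, \eqref{adelta}, \eqref{A}, \eqref{gamma} and $\Theta\le C$. For $1\le r<R\le2$ and $\delta\le d$ we obtain
\[
\omega(r,\delta)\le C\delta+Cd^{-1-\gamma}\,\Psi(\delta),\qquad\Psi(\delta):=\Theta(R,\delta^{1/\gamma})^{\gamma/p'}\,\Theta(R,\delta)^{1/p}.
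\]
For $\delta>d$ we simply have $\omega(r,\delta)\le C\delta/d$. The function $\delta^{-\beta/2}\Psi(\delta)$ is nonincreasing and at least $1$. Therefore, for all $0<\delta\le1$,
\[
\Theta(r,\delta)\le Cd^{-1-\gamma}\Psi(\delta)\le\frac12\Theta(R,\delta)+C(R-r)^{-(1+\gamma)p'}\,\Theta(R,\delta^{1/\gamma})^\gamma,
\]
with $C$ independent of $r$ and $R$. As $\Theta$ is nondecreasing in its first variable, the usual iteration lemma \cite[Lemma 6.1]{Giu} removes the term $\frac12\Theta(R,\delta)$. Replacing $\delta$ by $\delta^\gamma$, we arrive at
\[
\Theta(r,\delta^\gamma)\le C(R-r)^{-(1+\gamma)p'}\,\Theta(R,\delta)^\gamma .
\]

For $\delta_0\in(0,1)$ and $i\ge0$ let $t_i=\Theta(\frac32+2^{-i-1},\delta_0^{\gamma^i})$. Then $t_{i+1}\le C_1^{i+1}t_i^\gamma$, with $C_1\ge1$ independent of $\delta_0$. Since $\sum(i+1)\gamma^{-i-1}<\infty$, it follows that $t_i\le(C_2t_0)^{\gamma^i}$. Choose $\delta_0$, independently of $j$, so that $C_2t_0\le1/2$. Then $\omega(3/2,\delta_0^{\gamma^i})\le2^{-\gamma^i}$ for all $i$. Because $\omega$ is nondecreasing in $\delta$, this gives $(\mathrm D_b)$ for some $b>0$.

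\medskip
{\it Step 6. Two ways to improve the rate.}\quad
Let $\beta_*\in(0,2]$ be the supremum of the numbers $b$ for which $(\mathrm D_b)$ holds. Call $\kappa>0$ \emph{admissible} if $\beta(\kappa)<\beta_*$. For admissible $\kappa$ and $R<3/2$, \eqref{fubini} gives $\int_{\PP_R}K_0\le C$. Hence, by \eqref{sob2}, \eqref{A} and $K_0\ge1$,
\begin{equation}\label{mixed}
\int_{\PP_R}\Big(\|Z\|^p_{L^{p+\kappa}(\Pi)}+\|\sigma\|_{L^A(\Pi)}^{p/q}\Big)\le C .
\end{equation}
From here on, constants may depend on $r$, $R$ and $\kappa$. Define
\[
g(\kappa)=1+k\Big(\frac{1+\kappa}{q+\kappa}-\frac1{p+\kappa}\Big).
\]
By \eqref{gap}, for every $\kappa>0$,
\begin{equation}\label{gain}
g(\kappa)-\beta(\kappa)=\frac{[pq-k(q-p)]+[p+q-k(q-p)]\kappa+\kappa^2}{(p+\kappa)(q+\kappa)}>0 .
\end{equation}

\smallskip
\noindent{\bf Claim 1.} {\it If $\kappa$ is admissible and $g(\kappa)\le1$, then $(\mathrm D_{g(\kappa)})$ holds.}
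\smallskip

Take $m=\frac{q+\kappa}{1+\kappa}\le q$, so that $m'=A$. The condition $g(\kappa)\le1$ means that $m\ge p+\kappa$. By \eqref{amalgam},
\[
[\sigma]_{q',m'}\le\delta^{k(\frac1m-\frac1q)}\|\sigma\|_{L^A(\Pi)},\qquad[Z]_{p,m}\le\delta^{k(\frac1p-\frac1{p+\kappa})}\|Z\|_{L^{p+\kappa}(\Pi)} .
\]
These two exponents of $\delta$ and $\beta_0$ add up to $g(\kappa)$. The claim follows from \eqref{cacc1} and \eqref{mixed}.

\smallskip
\noindent{\bf Claim 2.} {\it If $\kappa$ is admissible and $\theta\in[0,\frac12]$ satisfies
\begin{equation}\label{theta}
\theta\,\beta(\kappa)\le g(\kappa)-1,\qquad\theta\,(q-p+\kappa)\le\kappa,
\end{equation}
then $(\mathrm D_{1/(1-\theta)})$ holds.}
\smallskip

Let $1\le r<R<3/2$. Let $\eta$ be given by Lemma \ref{cutoff} with $h=0$ and with $\Phi$ the integrand in \eqref{mixed}. Then $\|\sigma\|_{L^A(\Pi)}\le C$ on every good slice. For $|h|\le d$ put
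\[
W_h=|\sigma|\,(Z+Z(\cdot+h))^{1-p\theta}.
\]
We check that
\begin{equation}\label{W}
\int(|D\eta|\,W_h)^{\frac1{1-\theta}}\,dx\le C .
\end{equation}

If $p\theta>1$, then $W_h\le CS^{q-p\theta}$, because $S\le CZ$. The second condition in \eqref{theta} says that $\frac{q-p\theta}{1-\theta}\le q+\kappa$. So the integral of $W_h^{1/(1-\theta)}$ is bounded on good slices, and \eqref{W} follows.

If $p\theta\le1$, we use the first condition in \eqref{theta}, which says that $\frac1A+\frac{1-p\theta}{p+\kappa}\le1-\theta$. On a good slice, H\"older's inequality gives
\[
\int_{\Pi^i_t\cap Q_{r+d}}W_h^{\frac1{1-\theta}}\le C\Big(\|Z\|_{L^{p+\kappa}(\Pi^i_t)}+\|Z\|_{L^{p+\kappa}(\Pi^i_{t+h_i})}\Big)^{\frac{1-p\theta}{1-\theta}} .
\]
The last exponent is at most $1$. We integrate in $t$ and use \eqref{mixed} to obtain \eqref{W}.

By Lemma \ref{pointwise}(iii), the inequality $\eta\le\eta^{2\theta}$ and \eqref{W}, for $|h|\le\delta\le d$ we have
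\[
\int\eta|D\eta||\sigma||\tau_hDv|\,dx\le C\int\big(\eta^2\M(x,x+h)\big)^\theta\,|D\eta|\,W_h\,dx\le CX^\theta .
\]
We insert this in \eqref{cacc2} and absorb $X$ by Young's inequality. Since $\frac1{1-\theta}\le2$, the result is
\[
\omega(r,\delta)\le X\le C\delta^{\frac1{1-\theta}}+C\delta\,\omega(R,\delta).
\]
Using $\omega(R,\delta)\le C$ we first obtain $(\mathrm D_1)$. Then $\omega(R,\delta)\le C\delta$, and the same inequality proves the claim.

\medskip
{\it Step 7. Conclusion.}\quad
We show that $(\mathrm D_2)$ holds.

If $\beta_*\ge k$, every $\kappa$ is admissible. As $\kappa\to\infty$, both $\beta(\kappa)$ and $g(\kappa)-1$ tend to $k$. So \eqref{theta} holds with $\theta=\frac12$ for large $\kappa$, and Claim 2 gives $(\mathrm D_2)$.

Assume now that $\beta_*<k$. Let $\kappa_*=p\beta_*/(k-\beta_*)$, so that $\beta(\kappa_*)=\beta_*$ and every $\kappa<\kappa_*$ is admissible. By \eqref{gain}, $g(\kappa_*)>\beta_*$.

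Suppose that $\beta_*<1$, and choose an admissible $\kappa$ with $g(\kappa)>\beta_*$. If $g(\kappa)\le1$, Claim 1 gives $(\mathrm D_{g(\kappa)})$. Otherwise Claim 2 with $\theta=0$ gives $(\mathrm D_1)$. Both conclusions contradict the definition of $\beta_*$.

Hence $1\le\beta_*\le2$, and in particular $k\ge2$. Let $\theta_*=1-1/\beta_*$. We show that both inequalities in \eqref{theta} are strict at $(\kappa_*,\theta_*)$. For the first, $\theta_*\beta_*=\beta_*-1<g(\kappa_*)-1$. The second amounts to $(\beta_*-1)(q-p)<\kappa_*$. By \eqref{gap} we have $(k-1)(q-p)\le2p$, and therefore
\[
(\beta_*-1)(q-p)\le\frac{2(\beta_*-1)\,p}{k-1}<\frac{\beta_*\,p}{k-\beta_*}=\kappa_* .
\]
The strict inequality is obvious for $\beta_*=1$. For $\beta_*>1$ it follows from $2(\beta_*-1)\le\beta_*$ and $k-1>k-\beta_*$.

If $\beta_*<2$, then by continuity \eqref{theta} holds for some $\kappa<\kappa_*$ and some $\theta\in(\theta_*,\frac12]$. Since $1/(1-\theta)>\beta_*$, Claim 2 contradicts the definition of $\beta_*$. Thus $\beta_*=2$ and $\theta_*=\frac12$. Now \eqref{theta} holds with $\theta=\frac12$ and some $\kappa<\kappa_*$, and Claim 2 gives $(\mathrm D_2)$.

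By $(\mathrm D_2)$ and \eqref{mono},
\[
\int_{Q_1}|\tau_hV_p(Du_j)|^2\,dx\le C|h|^2\qquad\text{for }|h|\le1 .
\]
By \eqref{conv} the same estimate holds for $u$, so $V_p(Du)\in W^{1,2}(Q_1)$.

The Sobolev embedding now gives $Du\in L^{np/(n-2)}_{\loc}$ if $n\ge3$, and $Du\in L^t_{\loc}$ for all $t<\infty$ if $n=2$. Since \eqref{gap} implies $(n-2)q\le np$, we have $u\in W^{1,q}_{\loc}$. Lemma \ref{pointwise}(i) then gives $F'(Du)\in L^{q'}_{\loc}$. Finally, \eqref{VI} follows by differentiating the energy of $u+t\varphi$ at $t=0^+$, which is justified by dominated convergence.
\end{proof}

\section{Proof of Theorem \ref{sharp}}

\begin{proof}[Proof of Theorem \ref{sharp}]
In Step 1 we construct a homogeneous map and a divergence-free field. In Step 2 we find an integrand for which this field is the stress of the map, which proves (i). Step 3 proves (ii).

\medskip
{\it Step 1. The map and its stress.}\quad
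Fix $0<s<(n-2)/p$ and put
\[
b=k-s(p-1)>1,\qquad m=n-sp\in(2,k+1).
\]
Let $P(t)=\sum_{i=0}^Jc_it^i$ be a polynomial with nonnegative coefficients, to be chosen. For $e\in\mathbb S^{n-1}$ let $Y(e)=(\sqrt{c_i}\,e^{\otimes i})_{0\le i\le J}\in\R^N$, so that $Y(e)\cdot Y(\tilde e)=P(e\cdot\tilde e)$. Denote by $\nabla_S$ and $\Delta_S$ the gradient and the Laplacian on the sphere, and set
\[
\Lambda(e)=(1-s)\,Y\otimes e+\nabla_SY,\qquad\Sigma(e)=-\Delta_SY\otimes e+b\,\nabla_SY .
\]
With $e=x/|x|$, define
\[
u(x)=|x|^{1-s}Y(e),\qquad\sigma(x)=|x|^{-s(p-1)}\Sigma(e).
\]
Then $Du=|x|^{-s}\Lambda(e)$, $u\in W^{1,p}(B_1)$ and $\sigma\in L^{p'}(B_1)$. Away from the origin,
\[
\operatorname{div}\sigma=|x|^{-s(p-1)-1}(-b\Delta_SY+b\Delta_SY)=0 .
\]
Since $s(p-1)<n-1$, this also holds in the sense of distributions in $B_1$.

We shall choose $P$ so that
\begin{equation}\label{separation}
\langle\Sigma(e),\Lambda(e)\rangle=1,\qquad\langle\Sigma(e),\Lambda(\tilde e)\rangle\le1-c|e-\tilde e|^2\qquad\text{for all }e,\tilde e\in\mathbb S^{n-1}.
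\end{equation}
Let $t=e\cdot\tilde e$ and $T(t)=ktP'(t)-(1-t^2)P''(t)$. Differentiating $Y(e)\cdot Y(\tilde e)=P(t)$, we find
\begin{align*}
-\Delta_SY(e)\cdot Y(\tilde e)&=T,\\
\langle-\Delta_SY(e)\otimes e,\nabla_SY(\tilde e)\rangle&=(1-t^2)T',\\
\langle\nabla_SY(e),Y(\tilde e)\otimes\tilde e\rangle&=(1-t^2)P',\\
\langle\nabla_SY(e),\nabla_SY(\tilde e)\rangle&=tT+(k-1)(1-t^2)P' .
\end{align*}
Since $1-s+b=m$, it follows that
\[
\langle\Sigma(e),\Lambda(\tilde e)\rangle=\mathcal K_P(t):=m\,tT+(1-t^2)\big(T'+b(k-s)P'\big).
\]

We first evaluate this differential expression for $P(t)=\exp(\lambda(t-1))$, with $\lambda>0$. In terms of $y=\lambda(1-t)$ and $z=\lambda(1-t^2)\in[0,2y]$, we have $T=\lambda\exp(-y)(kt-z)$ and
\[
\mathcal K_P(t)=\lambda\exp(-y)\Big(mkt^2+(k+2-m)\,tz-z^2+\frac{k+b(k-s)}\lambda\,z\Big).
\]
As $m>2$, we can fix $\lambda$ with $(k+b(k-s))/\lambda\le m-2$. The expression in parentheses is then at most $mk+kz\le mk+2ky$. Hence $\mathcal K_P(1)=\lambda mk>0$ and
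\[
\frac{\mathcal K_P(t)}{\mathcal K_P(1)}\le\frac{1+2y/m}{1+y}=1-\Big(1-\frac2m\Big)\frac y{1+y}\le1-c(1-t)\qquad\text{on }[-1,1].
\]

The properties $\mathcal K_P(1)>0$ and $\mathcal K_P(1)-\mathcal K_P(t)\ge c(1-t)$ persist, with a smaller $c$, under perturbations of $P$ that are small in $\mathcal C^4([-1,1])$. We may therefore replace the exponential by a Taylor polynomial at $0$ of high degree, whose coefficients are positive. We multiply this polynomial by a constant so that $\mathcal K_P(1)=1$. Since $|e-\tilde e|^2=2(1-t)$, we obtain \eqref{separation}. In particular $\Lambda$ does not vanish, so $|Du|$ is comparable to $|x|^{-s}$.

\medskip
{\it Step 2. The integrand.}\quad
We construct a smooth, strongly convex body whose boundary contains each point $\Lambda(e)$, with normal $\Sigma(e)$ there. Extension results of this kind are due to Ghomi \cite{Gh}; here is a direct argument. For small $\varepsilon>0$ let
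\[
\Gamma(\xi)=\max_{e\in\mathbb S^{n-1}}\big\{\langle\Sigma(e),\xi\rangle+\varepsilon|\xi-\Lambda(e)|^2\big\}.
\]
Then $\Gamma-\varepsilon|\xi|^2$ is convex and $\Gamma(0)<1$. By \eqref{separation}, for $\xi=\Lambda(\tilde e)$ the maximum is attained only at $e=\tilde e$, and it is nondegenerate. By the implicit function theorem, $\Gamma$ is smooth on a neighbourhood $O$ of the compact set $\Lambda(\mathbb S^{n-1})$, and
\[
\Gamma(\Lambda(e))=1,\qquad\Gamma'(\Lambda(e))=\Sigma(e).
\]
Let $\chi\in\mathcal C_0^\infty(O)$ equal $1$ near $\Lambda(\mathbb S^{n-1})$, and let $\phi_\delta$ be a standard even mollifier. For small $\delta$ the function
\[
\widetilde\Gamma=\Gamma*\phi_\delta+\chi\,(\Gamma-\Gamma*\phi_\delta)
\]
is smooth, agrees with $\Gamma$ near $\Lambda(\mathbb S^{n-1})$, and satisfies $\widetilde\Gamma''\ge\varepsilon\,\mathrm{Id}$ and $\widetilde\Gamma(0)<1$.

The set $\{\widetilde\Gamma\le1\}$ is therefore a compact convex body with smooth, positively curved boundary and with $0$ in its interior. Let $H$ be its Minkowski functional. Away from the origin $H$ is smooth, and $H''(\xi)\ge0$ has kernel $\R\xi$. Hence $F_0=H^p/p$ has a positive definite Hessian there, homogeneous of degree $p-2$.

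We have $H(\Lambda(e))=1$, and $H'(\Lambda(e))$ is parallel to $\Sigma(e)$. Both of these matrices have scalar product $1$ with $\Lambda(e)$, so they are equal. By homogeneity, $F_0'(Du)=\sigma$.

It remains to regularize $F_0$ at the origin. Take $\chi_0\in\mathcal C_0^\infty(\{H<1\})$ with $0\le\chi_0\le1$ and $\chi_0=1$ near $0$, and set
\[
F=F_0+\chi_0\,(F_0*\phi_\delta-F_0).
\]
This function is smooth, and $F\ge F_0$ by Jensen's inequality. Near $0$ its Hessian is that of $F_0*\phi_\delta$, which is positive definite. On the rest of the support of $\chi_0$, $F$ is $\mathcal C^2$-close to $F_0$ for small $\delta$. Thus $F$ satisfies \eqref{controlled} and (H1) with $q=p$.

In $B_1$ we have $H(Du)=|x|^{-s}>1$, so $F'(Du)=\sigma$. By convexity, for every $\varphi\in W^{1,p}_0(B_1)$,
\[
\int_{B_1}\big(F(Du+D\varphi)-F(Du)\big)\,dx\ge\int_{B_1}\langle\sigma,D\varphi\rangle\,dx=0 .
\]
This proves (i).

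\medskip
{\it Step 3. Necessity of \eqref{gap}.}\quad
If $k(q-p)>p+q$, then $s=n/q<(n-2)/p$. The integrand given by (i) satisfies (H1) and (H2), and the minimizer is not in $W^{1,q}$ near the origin.

The remaining case is $pq<k(q-p)\le p+q$, which forces $p<2$. A counterexample for a smaller value of $q$ is also one for the given $q$. Decreasing $q$ towards $kp/(k-p)$ if necessary, we may assume that
\[
pq<k(q-p)\le q^2 .
\]
We use Marcellini's solution \cite{M91}. Write $x=(x',x_n)$, let $a=p/(q-p)$, and set
\[
\Omega=\{|x'|<1,\ 1<x_n<2\},\qquad u(x)=c_0\,x_n^{a+1}|x'|^{-a}.
\]
We have $p(a+1)=aq<k$. Hence $D'u\in L^p(\Omega)$ and $D_nu\in L^q(\Omega)$, and we can define $c_0>0$ by
\[
c_0^{q-p}(a+1)^{q-1}a(q-1)=a^{p-1}\big(k-a(q-1)\big).
\]
Using $(a+1)(p-1)=a(q-1)-1$, one checks that
\[
\operatorname{div}'\big(|D'u|^{p-2}D'u\big)+D_n\big((D_nu)^{q-1}\big)=0\qquad\text{for }x'\ne0 .
\]
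Since $(a+1)(p-1)<k-1$, the equation holds in $\Omega$ in the sense of distributions.

Now let
\[
F(\xi)=\frac1p|\xi'|^p+f(\xi_n),\qquad\text{where}\quad f(0)=1,\quad f'(t)=\max\{|t|,c_0\}^{q-2}\,t .
\]
This integrand is $\mathcal C^1$ and satisfies (H1). Because $p<2$ and $p\le q$, its distributional Hessian is at least $c(1+|\xi|^2)^{(p-2)/2}\,\mathrm{Id}$. So $F-cE$ is convex for small $c$, and (H2) follows from Lemma \ref{V}.

Since $D_nu\ge c_0$ in $\Omega$, the equation above reads $\operatorname{div}F'(Du)=0$. A compactly supported variation $\varphi$ for which $u+\varphi$ has finite energy satisfies $D'\varphi\in L^p$ and $D_n\varphi\in L^q$. By mollification it is an admissible test function in this equation, and by convexity $u$ is a local minimizer. Finally $q(a+1)=q^2/(q-p)\ge k$, so $D'u\notin L^q_{\loc}(\Omega)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} P. Bella, M. Sch\"affner, \emph{On the regularity of minimizers for scalar integral functionals with $(p,q)$-growth}, Anal. PDE 13 (2020), 2241--2257.

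\bibitem{CKP11} M. Carozza, J. Kristensen, A. Passarelli di Napoli, \emph{Higher differentiability of minimizers of convex variational integrals}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011), 395--411.

\bibitem{CKP14} M. Carozza, J. Kristensen, A. Passarelli di Napoli, \emph{Regularity of minimizers of autonomous convex variational integrals}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 13 (2014), 1065--1089.

\bibitem{DKK} C. De Filippis, L. Koch, J. Kristensen, \emph{Quantified Legendreness and the regularity of minima}, Arch. Ration. Mech. Anal. 248 (2024); arXiv:2312.14659.

\bibitem{DPV} E. Di Nezza, G. Palatucci, E. Valdinoci, \emph{Hitchhiker's guide to the fractional Sobolev spaces}, Bull. Sci. Math. 136 (2012), 521--573.

\bibitem{EP} M. Eleuteri, A. Passarelli di Napoli, \emph{On the validity of variational inequalities for obstacle problems with non-standard growth}, arXiv:2010.02964.

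\bibitem{ELM99} L. Esposito, F. Leonetti, G. Mingione, \emph{Higher integrability for minimizers of integral functionals with $(p,q)$ growth}, J. Differential Equations 157 (1999), 414--438.

\bibitem{ELM04} L. Esposito, F. Leonetti, G. Mingione, \emph{Sharp regularity for functionals with $(p,q)$ growth}, J. Differential Equations 204 (2004), 5--55.

\bibitem{Gh} M. Ghomi, \emph{Strictly convex submanifolds and hypersurfaces of positive curvature}, J. Differential Geom. 57 (2001), 239--271.

\bibitem{Gia} M. Giaquinta, \emph{Growth conditions and regularity, a counterexample}, Manuscripta Math. 59 (1987), 245--248.

\bibitem{Giu} E. Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.

\bibitem{HS} J. Hirsch, M. Sch\"affner, \emph{Growth conditions and regularity, an optimal local boundedness result}, Commun. Contemp. Math. 23 (2021).

\bibitem{K} L. Koch, \emph{Global higher integrability for minimisers of convex obstacle problems with $(p,q)$-growth}, arXiv:2109.09485.

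\bibitem{M89} P. Marcellini, \emph{Regularity of minimizers of integrals of the calculus of variations with non standard growth conditions}, Arch. Ration. Mech. Anal. 105 (1989), 267--284.

\bibitem{M91} P. Marcellini, \emph{Regularity and existence of solutions of elliptic equations with $p,q$-growth conditions}, J. Differential Equations 90 (1991), 1--30.

\bibitem{S21} M. Sch\"affner, \emph{Higher integrability for variational integrals with non-standard growth}, Calc. Var. Partial Differential Equations 60 (2021); arXiv:2005.05115.

\bibitem{S24} M. Sch\"affner, \emph{Lipschitz bounds for nonuniformly elliptic integral functionals in the plane}, arXiv:2402.06252.

\bibitem{SY} V. \v Sver\'ak, X. Yan, \emph{Non-Lipschitz minimizers of smooth uniformly convex functionals}, Proc. Natl. Acad. Sci. USA 99 (2002), 15269--15276.

\end{thebibliography}

\end{document}
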